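\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\C{\mathcal{C}}
\def\Z{\mathcal{Z}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Existence of infinitely many solutions to superlinear Dirichlet problems without oddness: the critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem
\[
-\Delta u=\mu_+(u^+)^{2^*-1}-\mu_-(u^-)^{2^*-1}+g(x,u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\]
where $\Omega\subset\R^N$ is any smooth bounded domain, $N\geq4$, $2^*=2N/(N-2)$ and $\mu_+,\mu_->0$. The nonlinearity need not be odd, not even at leading order. For a class of lower order terms $g$, we prove that one solution with a local linking structure forces the existence of infinitely many. In particular, for $N\geq7$ and $g=\lambda u$ there are solutions of arbitrarily large energy for all $\lambda,\mu_+,\mu_->0$. The same holds with a fixed small forcing term when $\lambda$ is not an eigenvalue. This removes the oddness assumption from [Devillanova--Solimini, Adv. Differential Equations 7 (2002), 1257--1280]. The proof replaces index theory by an induction over the sub-collections of a large family of bubbles, with an energy gain independent of the size of the family. It follows the scheme introduced for critical systems in [Tavares--You, Calc. Var. 59 (2020)].
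\end{abstract}

\section{Introduction}

Consider the Dirichlet problem
\begin{equation}\label{P}
\begin{cases}
-\Delta u=f(u)+g(x,u)&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\qquad f(s):=\mu_+(s^+)^{p-1}-\mu_-(s^-)^{p-1},
\end{equation}
where $\Omega\subset\R^N$ is a smooth bounded domain, $p:=2N/(N-2)$, $s^\pm:=\max\{\pm s,0\}$, $\mu_\pm>0$, and $g$ is subcritical. Let $F$ and $G$ be the primitives of $f$ and $g$ in $s$ which vanish at $s=0$. The solutions of \eqref{P} are the critical points of
\[
J(u):=\int_\Omega\frac12|\nabla u|^2-F(u)-G(x,u)\,dx,\qquad u\in H:=H^1_0(\Omega).
\]
We write $\lambda_1<\lambda_2\leq\dots$ for the Dirichlet eigenvalues of $-\Delta$ in $\Omega$, and set $\lambda_0:=-\infty$.

\medbreak

We begin with what is known for subcritical equations. Ambrosetti and Rabinowitz \cite{AR} proved that a superlinear Dirichlet problem with an \emph{odd} nonlinearity has infinitely many solutions. Whether oddness is really needed is a classical question; see \cite[Section II.7]{StruweBook}. For $-\Delta u=|u|^{r-2}u+h(x)$, infinitely many solutions were found in \cite{BB,Struwe80,Rab,BahriLions} under restrictions on $r$, the weakest being $2<r<(2N-2)/(N-2)$. See also \cite{Bahri} for generic $h$ and \cite{BGT} for nonzero boundary values. These works treat the equation as a perturbation of an odd one. If the leading term is not odd, then ODE methods apply in a ball \cite{CK}, whereas on a general domain the standard result, due to Wang \cite{Wang}, gives three nontrivial solutions.

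\medbreak

We turn to critical growth. For $\mu_+=\mu_-$ and $g=\lambda u$, \eqref{P} is the Brezis--Nirenberg problem \cite{BN}. Devillanova and Solimini \cite{DS} showed that it has infinitely many solutions for every $\lambda>0$ if $N\geq7$, and Schechter and Zou \cite{SZ} showed that infinitely many of them change sign. For lower dimensions and recent progress we refer to \cite{CW,SWY,LVWW,HLWW}. The multiplicity in \cite{DS,SZ} comes from the evenness of $J$. Without evenness, the results we are aware of give finitely many solutions for fixed data: see for instance \cite{Tarantello} for forcing terms and \cite{PS} for jumping nonlinearities. Note also that the critical exponent lies outside the range of \cite{BahriLions}.

We know of no result giving infinitely many solutions of \eqref{P} on a general domain when $\mu_+\neq\mu_-$, or when a fixed forcing term is added to the equation of \cite{DS}. Our purpose is to prove such results.

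\medbreak

The following assumptions are in force in the whole paper. We take
\begin{equation}\label{Hq}
N\geq4,\qquad q\geq2,\qquad p-1<q<p-\frac{2}{N-1}.
\end{equation}
The functions $g$ and $\nabla_xg$ are continuous on $\overline\Omega\times\R$, and there are $c,C>0$ such that
\begin{gather}
|g(x,s)-g(x,t)|\leq C(1+|s|+|t|)^{q-2}|s-t|,\qquad|\nabla_xg(x,s)|\leq C(1+|s|)^{q-1},\label{Hg1}\\
pG(x,s)-sg(x,s)\geq c|s|^q-C.\label{Hg2}
\end{gather}
The range \eqref{Hq} is nonempty for every $N\geq4$. It contains $q=2$ exactly when $N\geq7$.

\subsection{Main results}

We say that $J$ has a \emph{strict local linking} at $u_0$ if $H=H^-\oplus H^+$, with $\dim H^-<\infty$ and $H^+$ closed, and there is $r_0>0$ such that
\begin{equation}\label{LL}
J(u_0+e)<J(u_0)\ \text{ if } e\in H^-,\ 0<\|e\|\leq r_0;\qquad
J(u_0+v)>J(u_0)\ \text{ if } v\in H^+,\ 0<\|v\|\leq r_0 .
\end{equation}
The case $H^-=\{0\}$ of a strict local minimum is allowed.

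\begin{thm}\label{Main}
Assume \eqref{Hq}--\eqref{Hg2}, and suppose that \eqref{P} has a solution $u_0$ at which $J$ has a strict local linking. Then \eqref{P} has infinitely many solutions. If $u_0$ is an isolated critical point of $J$, then there are solutions $u_n$ with $J(u_n)\to+\infty$.
\end{thm}

The choice $u_0=0$ gives the theorem of Devillanova and Solimini without oddness.

\begin{cor}\label{CorBN}
Let $N\geq7$, $\mu_\pm>0$, and let $a_+,a_->0$ lie in the same interval $[\lambda_j,\lambda_{j+1})$, $j\geq0$. Then
\[
-\Delta u=a_+u^+-a_-u^-+\mu_+(u^+)^{p-1}-\mu_-(u^-)^{p-1},\qquad u\in H^1_0(\Omega),
\]
has solutions of arbitrarily large energy. In particular this holds for $a_+=a_-=\lambda$ and every $\lambda>0$.
\end{cor}

Superlinear lower order terms can be treated in every dimension $N\geq4$.

\begin{cor}\label{Corq}
Assume \eqref{Hq} with $q>2$. Let $g(s)=\lambda s+b_+(s^+)^{q-1}-b_-(s^-)^{q-1}$, where $\lambda\in\R$ and $b_\pm>0$. Then \eqref{P} has solutions of arbitrarily large energy.
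\end{cor}

\begin{cor}\label{CorForce}
Assume \eqref{Hq}--\eqref{Hg2} and that $\partial_sg$ is continuous. If \eqref{P} has a nondegenerate solution, then it has solutions of arbitrarily large energy. In particular, let $N\geq7$ and let $\lambda>0$ not be an eigenvalue. Then there is $h_0>0$ such that
\[
-\Delta u=\lambda u+f(u)+h(x),\qquad u\in H_0^1(\Omega),
\]
has solutions of arbitrarily large energy for every $h\in C^1(\overline\Omega)$ with $\|h\|_{H^{-1}}<h_0$.
\end{cor}

\begin{remark}
The ratio $\mu_+/\mu_-$ is arbitrary, and $h_0$ does not depend on the number of solutions. So these statements do not follow by perturbing the critical points of \cite{DS}, which would give at most finitely many solutions for a fixed perturbation.
\end{remark}

\begin{remark}
We do not treat subcritical equations, large forcing terms, or a linear $g$ when $N\leq6$. The lower bound for $q$ in \eqref{Hq} gives compactness. The upper bound is a limitation of the method and enters only through \eqref{ktau}.
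\end{remark}

\subsection{Structure of the paper}

Section \ref{sec2} concerns the limit problem. There we bound from below the energy near a straight chain of bubbles with alternating signs, uniformly in the number of bubbles. Section \ref{sec3} contains the compactness result, the corresponding bound for $J$, and a linking argument. The main results are proved in Section \ref{sec4}.

The strategy comes from the work of Tavares and You \cite{TY} on critical Schr\"odinger systems. They compare the level of a system with the levels obtained when some groups of components are replaced by fully concentrated ground states of the limit problem. They then argue by induction on the number of groups, using one gain $\delta$ for all sub-systems. Here the role of the groups is played by $k$ bubbles inside a single function. We allow any proper sub-collection to be fully concentrated, in which case only its limit energy is counted. If the energies of the solutions are bounded, an induction on the number of remaining bubbles pushes the whole family a distance $\delta$ below its reference level, with $\delta$ \emph{independent of $k$}. For topological reasons, however, the deformed family still contains a function close to an alternating chain. Its energy lies at most $o(1)$ below the reference level as $k\to\infty$, which is a contradiction.

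Several other ideas are borrowed. Bahri and Coron \cite{BC} reach a contradiction by letting the number of bubbles grow, and this number is the large parameter in the constructions of \cite{WY,SWY}. Linking with collinear configurations of alternating signs was used for point vortices in \cite{BP,Kuhl}. The manifolds $X_k$ of Subsection \ref{sub33} are a signed version of the ``epicycle'' manifolds from the mod $2$ topology of configuration spaces, see \cite{BCCLZ}. Proposition \ref{Compact} is a variant of the compactness theorem of \cite{DS}; see \cite{CP} for related results. As in \cite{DS}, it rests on a local Pohozaev identity. We give a short proof which covers our nonlinearities.

\subsection{Further notations}

\begin{itemize}
\item $D:=\mathcal D^{1,2}(\R^N)$, with $\langle u,v\rangle:=\int\nabla u\cdot\nabla v$ and norm $\|\cdot\|$. Extending functions by zero, we have $H\subset D$. The $L^t$ norm is $|\cdot|_t$.
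\item We write $x=(x',x_N)\in\R^{N-1}\times\R$. A line is \emph{vertical} if $x'$ is constant on it.
\item $\Pi:D\to H^-$ is the orthogonal projection onto $H$ followed by the projection along $H^+$.
\item The letters $c,C$ denote positive constants which may change from line to line. They never depend on the number $k$ of bubbles.
\end{itemize}

\section{The limit problem}\label{sec2}

Set $E(u):=\frac12\|u\|^2-\int_{\R^N}F(u)$ for $u\in D$. For $\sigma\in\{+,-\}$, $\tau>0$ and $y\in\R^N$ let
\[
U^\sigma(x):=\frac{[N(N-2)]^{\frac{N-2}4}}{(\mu_\sigma+|x|^2)^{\frac{N-2}2}},\qquad
U^\sigma_{\tau,y}(x):=\tau^{-\frac{N-2}2}U^\sigma\Big(\frac{x-y}\tau\Big).
\]
Then $\sigma U^\sigma_{\tau,y}$ solves $-\Delta u=f(u)$ in $\R^N$. With this normalization $U^+$ and $U^-$ have the same behaviour at infinity. We put $l_\sigma:=E(\sigma U^\sigma)>0$ and note that
\begin{equation}\label{alpha}
E(\alpha\sigma U^\sigma)=Nl_\sigma\Big(\frac{\alpha^2}2-\frac{\alpha^p}p\Big)\leq l_\sigma\quad\text{for }\alpha>0,\text{ with equality only if }\alpha=1.
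\end{equation}
We shall often use the bound
\begin{equation}\label{decay}
U^\sigma_{\tau,y}(x)\leq C\tau^s|x-y|^{-\frac{N-2}2-s},\qquad 0\leq s\leq\tfrac{N-2}2.
\end{equation}
Let $Z^\sigma_0:=U^\sigma$, and let $Z^\sigma_1,\dots,Z^\sigma_{N+1}$ be the derivatives of $U^\sigma_{\tau,y}$ with respect to $(\tau,y)$ at $(1,0)$.

\begin{lemma}\label{Single}
There are $\vartheta<1$ and $\psi^\sigma_0,\dots,\psi^\sigma_{N+1}\in C_c^\infty(\R^N)$ such that the matrix $(\int\psi^\sigma_mZ^\sigma_{m'})_{m,m'}$ is invertible and
\[
\int f'(\sigma U^\sigma)\phi^2\leq\vartheta\|\phi\|^2+C\sum_m\Big(\int\psi^\sigma_m\phi\Big)^2\qquad\forall\phi\in D.
\]
\end{lemma}

\begin{proof}[\bf Proof]
The problem $-\Delta\phi=\nu\mu_\sigma(U^\sigma)^{p-2}\phi$, $\phi\in D$, has discrete spectrum. By \cite{Rey,BE}, its first eigenvalue is $1$, with eigenspace $\R Z_0^\sigma$. The next one is $p-1$, with eigenspace spanned by $Z^\sigma_1,\dots,Z^\sigma_{N+1}$. This gives both claims with $(U^\sigma)^{p-2}Z_m^\sigma$ in place of $\psi_m^\sigma$. Now approximate these functions in $L^{p/(p-1)}$ by test functions, and increase $\vartheta$ slightly.
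\end{proof}

Let $k$ be even. We denote by $\Z_k$ the set of $z=(\tau,y_1,\dots,y_k)$ such that $\tau>0$ and $y_1,\dots,y_k$ lie on a common vertical line, in strictly increasing order. It is a manifold of dimension $N+k$. For $z\in\Z_k$ we put $\sigma_i:=(-1)^i$, $\mu_i:=\mu_{\sigma_i}$, $U_i:=U^{\sigma_i}_{\tau,y_i}$ and
\begin{gather*}
W_z:=\sum_{i=1}^k\sigma_iU_i,\qquad d_i:=\min_{j\neq i}|y_i-y_j|,\qquad\eta_i:=\frac\tau{d_i},\qquad I(z):=\sum_{i=1}^k\eta_i^{N-2},\\
\ell^z_{i,m}(v):=\tau^{-\frac{N+2}2}\int\psi_m^{\sigma_i}\Big(\frac{x-y_i}\tau\Big)v(x)\,dx .
\end{gather*}

\begin{lemma}\label{Chain}
There are $r,c,C>0$, independent of $k$, with the following property. If $z\in\Z_k$, $I(z)\leq r^2$, $v\in D$ and $\|v\|\leq3r$, then
\begin{equation}\label{chainest}
E(W_z+v)\geq\frac k2(l_++l_-)+c\big(I(z)+\|v\|^2\big)-C\sum_{i,m}\ell^z_{i,m}(v)^2 .
\end{equation}
Moreover, $|W_z|\leq\max_iU_i$ in $\R^N$, and $|W_z|\geq U_i/2$ in $B_\tau(y_i)$.
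\end{lemma}

\begin{proof}[\bf Proof]
We drop $z$ from the notation. The number $\eta:=\max_i\eta_i\leq I^{1/(N-2)}$ is small with $r$. We set $U_j:=0$ for $j\notin\{1,\dots,k\}$.

\smallskip
\noindent\textbf{Step 1: pointwise structure.} The set $\{U_i=U_{i+1}\}$ is a horizontal hyperplane. For small $\eta$ it meets the middle third of the segment $[y_i,y_{i+1}]$. These hyperplanes divide $\R^N$ into slabs $S_i\supset B_{d_i/3}(y_i)$. In $S_i$ we have $U_i\geq U_{i+1}\geq U_{i+2}\geq\dots$ and $U_i\geq U_{i-1}\geq U_{i-2}\geq\dots$. Since the signs alternate, it follows that in $S_i$
\begin{equation}\label{Ri}
\sigma_iW=U_i-R_i,\qquad0\leq(U_{i+1}-U_{i+2})+(U_{i-1}-U_{i-2})\leq R_i\leq U_{i+1}+U_{i-1}\leq2U_i .
\end{equation}
In particular $|W|\leq U_i$ in $S_i$. For each fixed $\Lambda\geq1$ we also get
\begin{equation}\label{core}
U_i/2\leq\sigma_iW\leq U_i\quad\text{in }B_{\Lambda\tau}(y_i)\subset S_i,\quad\text{if $\eta$ is small}.
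\end{equation}

\noindent\textbf{Step 2: error terms.} Since $p\leq4$, we have $U_i^{p-2}U_j^2\leq(U_iU_j)^{p/2}$ in $S_i$. By \eqref{decay}, $U_i^{p/2}\leq C\tau^{(N-1)/2}|x-y_i|^{-N+1/2}$. Hence
\begin{equation}\label{err1}
\sum_i\int_{S_i}U_i^{p-2}R_i^2\leq C\sum_{i<k}\int(U_iU_{i+1})^{p/2}\leq C\sum_{i<k}\Big(\frac\tau{|y_{i+1}-y_i|}\Big)^{N-1}\leq C\eta I .
\end{equation}
Define $\Xi$ by $-\Delta W=\sigma_i\mu_iU_i^{p-1}+\Xi$ in $S_i$. Outside $S_j$ we have $U_j\leq C\eta_j^{(N-2)/2}U^+_{d_j,y_j}$. Therefore
\[
|\Xi|\leq-C\Delta Y,\qquad Y:=\sum_j\eta_j^{\frac{N+2}2}U^+_{d_j,y_j}.
\]
Using \eqref{decay} with $s=(N-2)/2$ and the representation of a bubble as a Newtonian potential, we find
\[
\langle U^\sigma_{a,y},U^{\sigma'}_{b,\tilde y}\rangle\leq Cb^{\frac{N-2}2}U^\sigma_{a,y}(\tilde y)\leq C(ab)^{\frac{N-2}2}(a+|y-\tilde y|)^{2-N}.
\]
By convexity, $|y_{i+n}-y_i|^{2-N}\leq n^{1-N}\sum_{j=i}^{i+n-1}|y_{j+1}-y_j|^{2-N}$. Since $\sum_nn^{2-N}<\infty$, this yields $\sum_{i,j}\tau^{N-2}(d_j+|y_i-y_j|)^{2-N}\leq CI$. Thus $\sum_i\langle Y,U_i\rangle\leq C\eta^2I$ and $\|Y\|^2\leq C\eta^4I$, and so
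\begin{equation}\label{err2}
\int|\Xi||W|\leq C\eta^2I,\qquad\int|\Xi||v|\leq C\eta^2I^{1/2}\|v\| .
\end{equation}

\noindent\textbf{Step 3: the energy of $W$.} In $S_i$ we have $F(W)=\frac{\mu_i}pU_i^p-\mu_iU_i^{p-1}R_i+O(U_i^{p-2}R_i^2)$. Also $\int_{\R^N\setminus S_i}U_i^p\leq C\eta_i^N$. Writing $\|W\|^2=\int(-\Delta W)W$ and using \eqref{err1}--\eqref{err2}, we obtain
\[
E(W)=\frac k2(l_++l_-)+\frac12\sum_i\mu_i\int_{S_i}U_i^{p-1}R_i+O(\eta I).
\]
Fix $j$ and choose a neighbour $y_i$ of $y_j$ at distance $d_j$, say $i=j-1$. The point $y_{j+1}$, if it exists, is at distance at least $2d_j$ from $y_i$. Hence $U_j-U_{j+1}\geq c\tau^{-(N-2)/2}\eta_j^{N-2}$ in $B_\tau(y_i)$. The case $i=j+1$ is symmetric. Different indices $j$ correspond to different brackets in \eqref{Ri}, and all these brackets are nonnegative. For small $\eta$ we conclude that
\begin{equation}\label{E0}
E(W)\geq\frac k2(l_++l_-)+cI .
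\end{equation}

\noindent\textbf{Step 4: first and second variations.} Let $\varrho(x)$ be the distance from $x$ to the line which contains the points $y_i$. Hardy's inequality in $\R^{N-1}$ gives $\int v^2\varrho^{-2}\leq4\|v\|^2$. In $S_i$ we have $|\Delta W+f(W)|\leq|\Xi|+CU_i^{p-2}R_i$ and $U_i^{p-2}\leq C\varrho^{-2}$. By \eqref{err1}, \eqref{err2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{E1}
|E'(W)v|\leq C(\eta I)^{1/2}\|v\| .
\end{equation}
Take $R>1$ so large that $B_R(0)$ contains the supports of all $\psi_m^\sigma$. Let $\chi_i$ be the logarithmic cut-off which equals $1$ in $B_{R\tau}(y_i)$ and $0$ outside $B_{R^2\tau}(y_i)$. Then $|\nabla\chi_i|\leq(\varrho\log R)^{-1}$. In $S_i\setminus B_{R\tau}(y_i)$ we have $f'(W)\leq CU_i^{p-2}\leq CR^{-2}\varrho^{-2}$. We apply \eqref{core} with $\Lambda=R^2$, and then Lemma \ref{Single} to each $\chi_iv$:
\begin{align*}
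\int f'(W)v^2&\leq\sum_i\int f'(\sigma_iU_i)(\chi_iv)^2+\frac C{R^2}\|v\|^2\\
&\leq\Big[\vartheta\Big(1+\frac2{\log R}\Big)^2+\frac C{R^2}\Big]\|v\|^2+C\sum_{i,m}\ell_{i,m}(v)^2 .
\end{align*}
Fix $R$ so that the square bracket is a number $\vartheta'<1$, and take $\kappa>0$ with $(1+\kappa)\vartheta'<1$. By homogeneity,
\[
F(s+t)\leq F(s)+f(s)t+\tfrac{1+\kappa}2f'(s)t^2+C|t|^p\qquad\forall s,t\in\R.
\]
Together with \eqref{E0} and \eqref{E1}, this proves \eqref{chainest} for $r$ small.
\end{proof}

\section{Compactness, energy estimates and linking}\label{sec3}

\subsection{A uniform bound for truncated problems}

Fix $\bar q\in(q,p)$. For $1\leq M\leq\infty$ set $f_M(s):=\min\{1,(M/|s|)^{p-\bar q}\}f(s)$. Let $F_M$ be its primitive, and let $J_M$ be the functional $J$ with $F_M$ in place of $F$. Then $J_\infty=J$ and
\begin{equation}\label{AR}
\bar qF_M(s)\leq sf_M(s)\leq pF_M(s).
\end{equation}
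The gradient of $J_M$ is locally Lipschitz. By Dini's theorem, $J_M\downarrow J$ uniformly on compact subsets of $H$ as $M\uparrow\infty$. Since $sf_M(s)\geq c|s|^{\bar q}-C$ and $\bar q>q$, we have $2J_M(u)-J_M'(u)u\geq c\int uf_M(u)-C$. It follows that
\begin{equation}\label{bdd}
\|u\|^2\leq C\big(1+J_M(u)^++\|J_M'(u)\|\,\|u\|\big),
\end{equation}
with $C$ independent of $M$. In particular $J_M$ satisfies the Palais--Smale condition when $M<\infty$. Critical points of $J_M$ belong to $C^2(\overline\Omega)$ by \cite{BK} and elliptic regularity.

\begin{prop}\label{Compact}
Let $M_n\in[1,\infty]$ with $M_n\to\infty$. Let $u_n$ be critical points of $J_{M_n}$ with $\sup_nJ_{M_n}(u_n)<\infty$. Then $(u_n)$ is bounded in $L^\infty(\Omega)$. Consequently it is precompact in $C^1(\overline\Omega)$, and $u_n$ solves \eqref{P} for large $n$.
\end{prop}

\begin{proof}[\bf Proof]
It suffices to find a bounded subsequence. Put $\tilde f_n:=f_{M_n}+g$ and $\tilde F_n:=F_{M_n}+G$. By \eqref{bdd} we may assume that $u_n\rightharpoonup\bar u$, a solution of \eqref{P}, and that $|u_n|^p$ converges weakly to a measure on $\overline\Omega$. We have $|\Delta u_n|\leq C(1+|u_n|^{p-1})$. The usual Brezis--Kato iteration then bounds $u_n$ in $L^\infty$ near each point where this measure has small mass. So there is a finite set $\Sigma$ such that $u_n$ is bounded in $W^{2,t}_{loc}(\overline\Omega\setminus\Sigma)$ for all $t<\infty$. We fix $x_0\in\Sigma$ and prove that $u_n$ is bounded near $x_0$ as well.

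\smallskip
\noindent\textbf{Step 1: a bounded comparison solution.} Let $m:=|\bar u|_\infty+2$, and let $\rho>0$ be small. Choose a smooth domain $\omega$ and $\rho'>0$ such that
\[
\Omega\cap B_{\rho'}(x_0)\subset\omega\subset\Omega\cap B_\rho(x_0),\qquad\overline\omega\cap\Sigma=\{x_0\}.
\]
The set $\Gamma:=\partial\omega\cap B_{\rho'}(x_0)$ is contained in $\partial\Omega$, and it is empty if $x_0\in\Omega$. Thus $u_n\to\bar u$ uniformly on $\partial\omega$. The inverse of the Dirichlet Laplacian on $\omega$ has norm at most $\rho^2$ in $L^\infty$ and in $L^1$. For $\rho$ small and $n$ large, the contraction principle gives a solution of
\[
-\Delta a_n=\tilde f_n(x,a_n)\ \text{ in }\omega,\qquad a_n=u_n\ \text{ on }\partial\omega,\qquad|a_n|\leq m,
\]
and $a_n\to\bar u$ uniformly. The boundary values of $a_n$ do not change if $u_n$ is cut off near $x_0$. Hence $a_n$ is bounded in $W^{2,t}(\omega)$ for all $t<\infty$, and therefore in $C^1(\overline\omega)$.

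Set $v_n:=u_n-a_n$ and $A_n:=\int_\omega|\Delta v_n|$. Since $v_n=0$ on $\partial\omega$,
\begin{equation}\label{L1}
\int_\omega|v_n|\leq\rho^2A_n,\qquad\int_{\partial\omega}|\partial_\nu v_n|\leq A_n,\qquad|\{|v_n|>t\}|\leq C(A_n/t)^{\frac N{N-2}}.
\end{equation}
For the second inequality, split $\Delta v_n$ into its positive and negative parts. For the third, test with $v_n$ truncated at height $t$ and use Sobolev's inequality. Moreover $|\Delta v_n|\leq C(|v_n|+|v_n|^{p-1})$, with $C$ independent of $\rho$. For small $\rho$ this gives
\begin{equation}\label{An}
A_n\leq C\int_\omega|v_n|^{p-1}\to0 .
\end{equation}

\noindent\textbf{Step 2: two Pohozaev identities.} Let $X(x):=x-x_0$ if $x_0\in\Omega$, and $X(x):=x-x_0-\rho\nu(x_0)$ if $x_0\in\partial\Omega$, where $\nu$ is the outer normal. For small $\rho$ we have $|X|\leq2\rho$ in $\omega$ and $X\cdot\nu\leq0$ on $\Gamma$. Both $u=u_n$ and $u=a_n$ satisfy
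\[
\int_\omega\mathcal P_n(x,u)=\int_{\partial\omega}\partial_\nu u\,X\cdot\nabla u-\frac12|\nabla u|^2X\cdot\nu+\frac{N-2}2u\,\partial_\nu u+\tilde F_n(x,u)X\cdot\nu,
\]
where $\mathcal P_n(x,s):=\frac{N-2}2(p\tilde F_n-s\tilde f_n)+X\cdot\nabla_xG$. By \eqref{Hg1}, \eqref{Hg2} and \eqref{AR}, we have $\mathcal P_n(x,s)\geq c|s|^q-C$ if $\rho$ is small. We now fix $\rho$ and $\omega$. The functions $\mathcal P_n(x,\cdot)$ are uniformly Lipschitz on $[-m-1,m+1]$. Considering separately $|v_n|\leq1$ and $|v_n|>1$, we get
\[
\mathcal P_n(x,u_n)-\mathcal P_n(x,a_n)\geq c|v_n|^q-C|v_n| .
\]
On $\Gamma$, the difference of the two boundary integrands is
\[
\tfrac12X\cdot\nu\big((\partial_\nu u_n)^2-(\partial_\nu a_n)^2\big)\leq X\cdot\nu\,\partial_\nu a_n\,\partial_\nu v_n\leq C|\partial_\nu v_n| .
\]
On $\partial\omega\setminus\Gamma$ it is also at most $C|\partial_\nu v_n|$, because there $u_n=a_n$ and both gradients are bounded. Subtracting the identities and using \eqref{L1}, we obtain $\int_\omega|v_n|^q\leq CA_n$.

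\smallskip
\noindent\textbf{Step 3: conclusion.} Let $T>0$. By \eqref{An}, the last inequality in \eqref{L1}, and Step 2,
\[
A_n\leq C\int_0^Tt^{p-2}|\{|v_n|>t\}|\,dt+CT^{p-1-q}\int_\omega|v_n|^q\leq C\big((TA_n)^{\frac2{N-2}}+T^{p-1-q}\big)A_n .
\]
Recall that $q>p-1$. Taking first $T$ and then $n$ large, we find $A_n=0$. Thus $u_n=a_n$ in $\omega$ for large $n$.
\end{proof}

\begin{lemma}\label{Gradient}
Let $u_0\in H$ and $c_1<c_2$.
\begin{itemize}
\item[(i)] Let $0<\rho\leq\infty$ and $\mathcal A_M:=\{u\in H:|u-u_0|_2\leq\rho,\ c_1\leq J_M(u)\leq c_2\}$. If $\mathcal A_\infty$ contains no solution of \eqref{P}, then $\inf_{\mathcal A_M}\|J_M'\|>0$ for every large finite $M$.
\item[(ii)] Let $0<\rho<\infty$, and suppose that no solution satisfies $\rho/2\leq|u-u_0|_2\leq\rho$. Then there is $\gamma>0$ such that, for all large $M$, we have $\|J_M'(u)\|\geq\gamma$ whenever $\rho/2\leq|u-u_0|_2\leq\rho$ and $J_M(u)\leq c_2$.
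\end{itemize}
\end{lemma}

\begin{proof}[\bf Proof]
If (i) fails, the Palais--Smale condition gives critical points of $J_{M_n}$ in $\mathcal A_{M_n}$, with $M_n\to\infty$. By Proposition \ref{Compact} they are eventually solutions in $\mathcal A_\infty$. If (ii) fails, \eqref{bdd} gives a bounded sequence in the annulus with $J_{M_n}'(u_n)\to0$ and $M_n\to\infty$. A weak limit point of it is a solution in the annulus.
\end{proof}

\subsection{A uniform energy estimate near chains}

From now on $u_0$ is a solution which satisfies \eqref{LL}. The reference level is
\[
L_k:=J(u_0)+\frac k2(l_++l_-).
\]
Let $c_0:=\frac18\min_\sigma|U^\sigma|_{L^p(B_1(0))}$. We fix $r\leq\min\{r_0,1/4\}$ for which Lemma \ref{Chain} holds. We take it so small that $r<\frac12\min_\sigma\|U^\sigma\|$, that $\|v\|\leq r$ implies $|v|_p\leq c_0$, and that $I(z)\leq r^2$ implies $\eta_i\leq1/4$ and
\begin{equation}\label{far}
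|U^\sigma_{a,x}|_{L^p(B_\tau(y_i))}\leq c_0\qquad\text{whenever }a>0,\ |x-y_i|\geq d_i/2 .
\end{equation}
The last condition can be met because, by \eqref{decay} with $s=0$, the left-hand side is at most $C\eta_i^{(N-2)/2}$.

We call a pair $(u,z)\in H\times\Z_k$ \emph{balanced} if $v:=u-u_0-W_z$ satisfies
\[
I(z)+\|v\|^2<r^2,\qquad\Pi v=0,\qquad\ell^z_{i,m}(v)=0\quad\forall i,m.
\]
For such a pair, Lemma \ref{Chain} gives
\begin{equation}\label{mass}
|u-u_0|_{L^p(B_\tau(y_i))}\geq3c_0\qquad\forall i .
\end{equation}
In particular each $B_\tau(y_i)$ meets $\Omega$. Since $\tau\leq|y_k-y_1|/4$, it follows that $\sum_id_i\leq2|y_k-y_1|\leq4\operatorname{diam}\Omega$. By convexity, $1\geq I(z)\geq ck^{N-1}\tau^{N-2}$. By \eqref{Hq} we can fix $\theta$ with $\frac{N-2}{N-1}<\theta<\min\{1,\frac{N-2}2(p-q)\}$. Every balanced pair then satisfies
\begin{equation}\label{ktau}
k\tau^\theta\leq Ck^{1-\theta\frac{N-1}{N-2}},
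\end{equation}
and the right-hand side tends to $0$ as $k\to\infty$.

\begin{lemma}\label{Lower}
Let $(u_n,z_n)\in H\times\Z_{k_n}$ be balanced pairs with $k_n\tau_n^\theta\to0$, and let $v_n:=u_n-u_0-W_{z_n}$. Then $\liminf_n(J(u_n)-L_{k_n})\geq0$. If $J(u_n)-L_{k_n}\to0$, then $I(z_n)+\|v_n\|^2\to0$.
\end{lemma}

\begin{proof}[\bf Proof]
Write $W_n:=W_{z_n}$. We use $|W_n|\leq\max_iU_i$ and \eqref{decay} with $s=\theta/q$. For every ball $B$ they give $\int_B|W_n|^q\leq C_Bk_n\tau_n^\theta\to0$. Moreover $|\Delta W_n|_1\leq Ck_n\tau_n^{(N-2)/2}\to0$.

Pass to any subsequence such that $v_n\rightharpoonup v_0$ in $D$. Since $v_n=-W_n$ outside $\Omega$, we have $v_0\in H$. Also $\Pi v_0=0$, so $v_0\in H^+$, and $\|v_0\|\leq r_0$. Take $\bar v\in C_c^\infty(\Omega)$ with $\|\bar v-v_0\|\leq r$, and put
\[
\bar u:=u_0+\bar v\in H\cap L^\infty(\Omega),\qquad\zeta_n:=u_n-\bar u=W_n+(v_n-\bar v)\in H .
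\]
Then
\[
J(u_n)-E(\zeta_n)=\frac12\|\bar u\|^2+\langle\bar u,\zeta_n\rangle-\int_\Omega\big[F(\bar u+\zeta_n)-F(\zeta_n)+G(x,\bar u+\zeta_n)\big].
\]
Here $\langle\bar u,W_n\rangle=-\int\bar u\,\Delta W_n\to0$, and $\zeta_n\to v_0-\bar v$ in $L^q(\Omega)$. Since $p-1<q$, the integrand is bounded in absolute value by $C(1+|\zeta_n|^q)$. Hence
\[
J(u_n)-E(\zeta_n)\to J(u_0+v_0)-E(v_0-\bar v).
\]
Furthermore $\sum_{i,m}\ell^{z_n}_{i,m}(\bar v)^2\leq C|\bar v|_\infty^2k_n\tau_n^{N-2}\to0$. We apply Lemma \ref{Chain} to $E(\zeta_n)$, and then let $\bar v\to v_0$ in $H$. This yields
\[
J(u_n)-L_{k_n}\geq J(u_0+v_0)-J(u_0)+c\big(I(z_n)+\|v_n-v_0\|^2\big)+o(1).
\]
Both claims now follow from \eqref{LL}.
\end{proof}

Arguing by contradiction with Lemma \ref{Lower} and \eqref{ktau}, we obtain the following.

\begin{cor}\label{Barrier}
There is $\beta>0$ such that, for each $\delta>0$ and all large $k$, every balanced pair $(u,z)\in H\times\Z_k$ with $J(u)\leq L_k+\beta$ satisfies
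\[
J(u)>L_k-\delta,\qquad I(z)+\|u-u_0-W_z\|^2\leq r^2/2 .
\]
\end{cor}

\subsection{Construction of a linking family}\label{sub33}

We may assume that $B_{3\rho_0}(0)\subset\Omega$. A \emph{configuration} is a finite set $\C\subset\R^N$ in which each point $x$ carries a sign $\sigma_x$. For $k=2,4,8,\dots$ we define sets $X_k$ of configurations with $k/2$ points of each sign.
\begin{itemize}
\item The elements of $X_2$ consist of a negative point $-\xi$ and a positive point $\xi$, where $|\xi|=\rho_0$.
\item The elements of $X_{2k}$ are the unions $(-\xi+\frac1{10}\C)\cup(\xi+\frac1{10}\C')$, where $|\xi|=\rho_0$ and $\C,\C'\in X_k$.
\end{itemize}
All these configurations have barycentre $0$ and lie in $B_{10\rho_0/9}(0)$. The two halves of an element of $X_{2k}$ are far apart compared with their diameters. So the element determines $(\xi,\C,\C')$ up to the free involution $(\xi,\C,\C')\mapsto(-\xi,\C',\C)$. By induction we obtain two facts.
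\begin{itemize}
\item[(X1)] $X_k$ is a compact manifold without boundary, of dimension $(N-1)(k-1)$. Exactly one element $\C_*\in X_k$ lies on a vertical line with signs $-,+,\dots,-,+$ from bottom to top.
\item[(X2)] For $\C$ near $\C_*$, label the points $x_1,\dots,x_k$ from bottom to top. Then $(\C,y')\mapsto(x_i'-y')_{i=1}^k$ is a local diffeomorphism from $X_k\times\R^{N-1}$ to $\R^{(N-1)k}$ at $(\C_*,0)$.
\end{itemize}
Indeed, in (X1) we may take $\xi=(0,\rho_0)$, and both halves must then be of the same type as $\C_*$. For (X2), the horizontal parts of the $k-1$ vectors $\xi$ used in the construction are coordinates near $\C_*$. In these coordinates the map is linear. It is injective, since $y'$ and these horizontal parts are recovered from barycentres. Finally, the dimensions agree.

Fix $r_1\in(0,r_0]$. Let $P$ be the compact metrizable space of all $\pi=(\C,t,\alpha,e)$ such that
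\[
\C\in X_k,\qquad t\in[0,1]^{\C},\quad\sum_{x\in\C}t_x=1,\qquad\alpha\in[\tfrac12,\tfrac32]^{\C},\qquad e\in H^-,\quad\|e\|\leq r_1 .
\]
It is a fibre bundle over $X_k$, because the points of $\C$ can be labelled locally. We use the following subsets of $P$:
\begin{itemize}
\item $P_j$, where at most $j$ of the numbers $t_x$ are positive; thus $P_0=\emptyset$ and $P_k=P$;
\item $P'$, where $\|e\|=r_1$ or $\alpha_x\in\{\frac12,\frac32\}$ for some $x$;
\item $P^\circ:=P\setminus(P_{k-1}\cup P')$, a manifold of dimension $N(k-1)+k+\dim H^-$.
\end{itemize}

Choose $\chi\in C_c^\infty(B_{\rho_0}(0))$ equal to $1$ near $0$. We take its support so small that, for every $\C\in X_k$, the functions $\chi(\cdot-x)$, $x\in\C$, have disjoint supports. For $\eps\in[0,1]$, $\pi\in P$ and $w\in H$ define
\begin{align}
u_\eps(\pi,w)&:=u_0+e+w+\sum_{x:\,\eps t_x>0}\alpha_x\sigma_x\,\chi(\cdot-x)\,U^{\sigma_x}_{\eps t_x,x}\in H,\nonumber\\
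\E_\eps(\pi,w)&:=J(u_\eps(\pi,w))+\sum_{x:\,\eps t_x=0}E(\alpha_x\sigma_xU^{\sigma_x}).\label{defE}
\end{align}
So a bubble of scale zero disappears from the function, but its limit energy is still counted.

\begin{lemma}\label{Cont}
The map $(\eps,\pi,w)\mapsto(\E_\eps(\pi,w),u_\eps(\pi,w))$ is continuous from $[0,1]\times P\times H$ to $\R\times L^2(\Omega)$. For $\eps>0$, the map $u_\eps$ is continuous from $(P_j\setminus P_{j-1})\times H$ to $H$.
\end{lemma}

\begin{proof}[\bf Proof]
Take a convergent sequence of arguments and label the points. Along a subsequence, each scale $\eps t_x$ is identically zero, or has a positive limit, or is positive and tends to zero. Bubbles of the second kind converge in $H$. Those of the third kind have disjoint supports. They tend to $0$ weakly in $H$, a.e. and in $L^q$, and they differ from the uncut bubbles by $o(1)$ in $D$. By the Brezis--Lieb lemma \cite{BL}, each of them contributes $E(\alpha_x\sigma_xU^{\sigma_x})+o(1)$ to $J$. This proves the first claim. The third kind does not occur in the situation of the second claim.
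\end{proof}

By \eqref{LL} and \eqref{alpha}, the function
\[
\E^0(\pi):=\E_0(\pi,0)=J(u_0+e)+\sum_{x\in\C}E(\alpha_x\sigma_xU^{\sigma_x})
\]
satisfies $\E^0\leq L_k$, with equality only if $e=0$ and all $\alpha_x=1$. Moreover, there is $\delta_0>0$, depending on $r_1$ but not on $k$, such that
\begin{equation}\label{d0}
\E^0\leq L_k-\delta_0\quad\text{on }P'.
\end{equation}
By Lemma \ref{Cont}, $\E_\eps(\cdot,0)\to\E^0$ uniformly on $P$ as $\eps\to0$. We call a continuous map $w:[0,1]\times P\to H$ a \emph{deformation} if it vanishes on $(\{0\}\times P)\cup([0,1]\times P')$.

\begin{prop}\label{Link}
Let $0<\delta\leq\delta_0/3$. For every sufficiently large $k=2^n$ there is $\eps_k>0$ such that the following holds for $0<\eps<\eps_k$. If $w$ is a deformation with $\E_\eps(\pi,w(s,\pi))\leq L_k+\beta$ for all $(s,\pi)$, then
\[
\max_{\pi\in P}\E_\eps(\pi,w(1,\pi))>L_k-\delta .
\]
\end{prop}

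\begin{proof}[\bf Proof]
Fix $k$ for which Corollary \ref{Barrier} holds. Take $\eps$ so small that $\E_\eps(\cdot,0)\leq L_k-2\delta$ on $P'$. For $(s,\pi,z)\in[0,1]\times P^\circ\times\Z_k$ set
\[
u:=u_\eps(\pi,w(s,\pi)),\qquad v:=u-u_0-W_z,\qquad\Phi(s,\pi,z):=\big(\Pi v,(\ell^z_{i,m}(v))_{i,m}\big).
\]
We restrict $\Phi$ to the open set $\mathcal O$ where $I(z)+\|v\|^2<r^2$. It is continuous, with values in $H^-\times\R^{(N+2)k}$. This space has the same dimension as $P^\circ\times\Z_k$. At a zero of $\Phi$ the pair $(u,z)$ is balanced, and $J(u)=\E_\eps(\pi,w(s,\pi))$. By Corollary \ref{Barrier}, it is therefore enough to find a zero with $s=1$. We do so with the mod $2$ degree.

\smallskip
\noindent\textbf{Step 1: the zero set is compact.} Let $(s_n,\pi_n,z_n)$ be zeros, with corresponding functions $u_n,v_n$. We may assume that $(s_n,\pi_n)\to(s,\pi)\in[0,1]\times P$. By Corollary \ref{Barrier} and Lemma \ref{Cont}, $\E_\eps(\pi,w(s,\pi))\geq L_k-\delta$. Hence $\pi\notin P'$. Let $\C_0$ be the set of points $x$ of the limit configuration with $t_x=0$. Since $\sum t_x=1$, it has at most $k-1$ elements. We can write
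\begin{equation}\label{split}
u_n-u_0=b+\sum_{x\in\C_0}\alpha_x\sigma_xV_{x,n}+o(1)\quad\text{in }D,
\end{equation}
where $b\in H$ is fixed and $V_{x,n}$ is a bubble whose centre tends to $x$ and whose scale tends to $0$. By \eqref{mass} and \eqref{ktau}, we may also assume that $\tau_n$ and all $y_{i,n}$ converge.

Suppose that $\tau_n\to0$. On each ball $B_{\tau_n}(y_{i,n})$, the $L^p$ norms of $b$ and of all but at most one of the $V_{x,n}$ tend to $0$. By \eqref{mass}, for each $i$ there is $x\in\C_0$ such that the $L^p$ norm of $V_{x,n}$ on this ball exceeds $c_0$ for large $n$. Two indices $i\neq i'$ share the same $x$. By \eqref{far}, the centre of $V_{x,n}$ then lies in $B_{d_i/2}(y_{i,n})\cap B_{d_{i'}/2}(y_{i',n})$. But this set is empty.

Hence $\tau_n$ has a positive limit. Since $d_i\geq4\tau_n$, we get $z_n\to z\in\Z_k$ and $W_{z_n}\to W_z$ in $D$. If $\C_0\neq\emptyset$, then \eqref{split} gives $\liminf\|v_n\|\geq\frac12\min_\sigma\|U^\sigma\|>r$, which is false. So $\pi\in P^\circ$ and $v_n$ converges in $D$. By Corollary \ref{Barrier}, $I(z_n)+\|v_n\|^2\leq r^2/2$. Thus $(s,\pi,z)\in\mathcal O$, and it is a zero.

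By homotopy invariance, the mod $2$ degree of $\Phi(s,\cdot)$ at $0$ does not depend on $s$. At $s=0$ it does not involve $w$. It remains to show that it equals $1$ for small $\eps$.

\smallskip
\noindent\textbf{Step 2: location of the zeros for $s=0$.} Let $(\pi,z)$ be zeros along a sequence $\eps\to0$. We omit the index and pass to subsequences freely. All the bubbles in $u$ now concentrate. The argument just used for $\C_0\neq\emptyset$ therefore shows that $\tau\to0$. Since $J(u)=\E^0(\pi)+o(1)\leq L_k+o(1)$, Lemma \ref{Lower} gives
\[
I(z)\to0,\qquad\|v\|\to0,\qquad e\to0,\qquad\alpha_x\to1\quad\forall x.
\]
Fix $i$, and rescale the identity $u-u_0=W_z+v$ around $y_i$ by the factor $\tau$. We obtain
\[
\sum_{x\in\C}\sigma_xU^{\sigma_x}_{\eps t_x/\tau,\,(x-y_i)/\tau}\rightharpoonup\sigma_iU^{\sigma_i}\quad\text{in }D.
\]
The points of $\C$ are uniformly separated. So all but at most one of the centres $(x-y_i)/\tau$ tend to infinity, and the corresponding terms tend weakly to $0$. It follows that there is $x_i\in\C$ with
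\[
\sigma_{x_i}=\sigma_i,\qquad a_i:=\eps t_{x_i}/\tau\to1,\qquad b_i:=(x_i-y_i)/\tau\to0 .
\]
The points $x_i$ are distinct because $I(z)\to0$, so they exhaust $\C$. By (X1), $\C\to\C_*$ and $y'\to0$, where $y'$ is the common horizontal part of the $y_i$.

\smallskip
\noindent\textbf{Step 3: computation of the degree.} For $(\C,y')$ in a fixed small neighbourhood of $(\C_*,0)$, we use the variables
\[
\zeta:=\big(e,(\alpha_{x_i}-1,\ a_i-1,\ b_i)_{i=1}^k\big)\in H^-\times\R^{(N+2)k}.
\]
Let $\mathcal B$ be a small closed ball centred at $0$ in this space. For small $\eps$, each $\zeta\in\mathcal B$ comes from exactly one $(\pi,z)$, which depends continuously on $\zeta$. Indeed, $\tau=\eps/\sum_ia_i$ and $t_{x_i}=a_i/\sum_ja_j$. Next, the equations $x_i'-y'=\tau b_i'$ determine $(\C,y')$ by (X2). Finally, $y_i=x_i-\tau b_i$.

If $\mathcal B$ is small enough, and then $\eps$ is small, these points lie in the slice $s=0$ of $\mathcal O$. By Step 2, all zeros of $\Phi(0,\cdot)$ correspond to interior points of $\mathcal B$ when $\eps$ is small. As $\eps\to0$, the map $\Phi(0,\cdot)$ converges uniformly on $\mathcal B$ to
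\[
\Phi_0(\zeta):=\Big(e,\Big(\sigma_i\int\psi_m^{\sigma_i}\big(\alpha_{x_i}U^{\sigma_i}_{a_i,b_i}-U^{\sigma_i}\big)\Big)_{i,m}\Big).
\]
We have $\Phi_0(0)=0$, and $\Phi_0'(0)$ is invertible by Lemma \ref{Single}. We choose $\mathcal B$ so small that $0$ is the only zero of $\Phi_0$ in it. Then the degree equals $1$ for small $\eps$.
\end{proof}

\section{Proof of the main theorems}\label{sec4}

\subsection{Proof of Theorem \ref{Main}}

If $u_0$ is not isolated, there are already infinitely many solutions. So let $u_0$ be isolated, and suppose by contradiction that
\begin{equation}\label{contra}
J(u)\leq R\quad\text{for every solution $u$ of \eqref{P}}.
\end{equation}

\noindent\textbf{Choice of the constants.} By Proposition \ref{Compact}, the set of solutions is compact in $H$. Hence there is $\rho>0$ such that $u_0$ is the only solution with $|u-u_0|_2\leq\rho$. Put $\underline l:=\min\{l_+,l_-\}$ and $\overline l:=\max\{l_+,l_-\}$. Fix an integer $j_0\geq1$ with $J(u_0)+j_0\underline l\geq R$. Let $\gamma$ be given by Lemma \ref{Gradient}(ii) for $c_2=J(u_0)+(j_0+1)\overline l$. In the definition of $P$, choose $r_1$ so that $|e|_2\leq\rho/4$ whenever $\|e\|\leq r_1$. This determines $\delta_0$. Now fix $\delta>0$ such that
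\begin{equation}\label{delta}
\delta\leq\min\Big\{\beta,\frac{\delta_0}3,\frac{\underline l}{10}\Big\},\qquad\frac{3\delta}{\gamma\sqrt{\lambda_1}}<\frac\rho{2j_0}.
\end{equation}
None of these constants depends on $k$. We next fix $k=2^n$, and then $\eps$, as in Proposition \ref{Link}. We take $\eps$ so small that
\begin{equation}\label{start}
\E_\eps(\pi,0)<\E^0(\pi)+\delta,\qquad|u_\eps(\pi,0)-u_0|_2<\rho/2\qquad\forall\pi\in P .
\end{equation}
Set $\rho_j:=\frac\rho2(1+j/j_0)$ for $0\leq j\leq j_0$, and $\rho_j:=\infty$ for $j>j_0$.

\begin{lemma}\label{Induction}
Assume \eqref{contra}. For each $j=0,\dots,k$ there is a deformation $w_j$ such that
\begin{itemize}
\item[(a)] $\E_\eps(\pi,w_j(s,\pi))<\E^0(\pi)+\delta$ for all $(s,\pi)\in[0,1]\times P$;
\item[(b)] $\E_\eps(\pi,w_j(1,\pi))<L_k-\delta$ for all $\pi\in P_j$;
\item[(c)] $|u_\eps(\pi,w_j(1,\pi))-u_0|_2<\rho_j$ for all $\pi\in P$.
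\end{itemize}
\end{lemma}

\begin{proof}[\bf Proof]
We argue by induction on $j$, the number of bubbles of positive scale. By \eqref{start}, we can take $w_0=0$. Suppose that $w_{j-1}$ is given, and write
\[
w(\pi):=w_{j-1}(1,\pi),\qquad u(\pi):=u_\eps(\pi,w(\pi)),\qquad\E(\pi):=\E_\eps(\pi,w(\pi)).
\]
By (a), (b), \eqref{d0} and compactness, there is $\kappa\in(0,\delta/2)$ such that
\begin{equation}\label{kappa}
\E+\kappa<\E^0+\delta\ \text{ on }P,\qquad\E<L_k-\delta-2\kappa\ \text{ on }P_{j-1}\cup P'.
\end{equation}
Define
\[
T(\pi):=\E(\pi)-(L_k-\delta-2\kappa)\leq3\delta,\qquad K:=\{\pi\in P_j:T(\pi)\geq0\}.
\]
The set $K$ is compact and disjoint from $P_{j-1}\cup P'$. By Lemma \ref{Cont}, $u(K)$ is compact in $H$. For $\pi\in K$ we have $L_k-2\delta\leq\E(\pi)<\E^0(\pi)+\delta$, and exactly $k-j$ bubbles have scale zero. Subtracting their energies in \eqref{defE}, and using \eqref{LL} and \eqref{alpha}, we obtain
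\begin{equation}\label{window}
J(u_0)+j\underline l-2\delta\leq J(u(\pi))\leq J(u_0)+j\overline l+\delta\qquad\forall\pi\in K.
\end{equation}

\noindent\textbf{Step 1: a flow on $u(K)$.} Consider
\[
\mathcal A_M:=\big\{u\in H:\ |u-u_0|_2\leq\rho_j,\ \ J(u_0)+(j-\tfrac12)\underline l\leq J_M(u)\leq J(u_0)+(j+1)\overline l\big\}.
\]
The set $\mathcal A_\infty$ contains no solution. For $j\leq j_0$ this follows from the choice of $\rho$, and for $j>j_0$ from \eqref{contra}. Fix a large finite $M$ for which both parts of Lemma \ref{Gradient} apply, and such that $J_M\leq J+\kappa$ on $u(K)$. For $\pi\in K$ solve
\[
\partial_t\varphi=-\frac{\nabla J_M(\varphi)}{\|\nabla J_M(\varphi)\|^2},\qquad\varphi(0,\pi)=u(\pi).
\]
Along this flow $J_M$ decreases at unit rate, and the speed is bounded in $\mathcal A_M$. By \eqref{delta} and \eqref{window}, the two energy inequalities in the definition of $\mathcal A_M$ remain strict for $0\leq t\leq3\delta$. We check the remaining one.

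\emph{Case 1: $j\leq j_0$.} While $\rho/2\leq|\varphi-u_0|_2\leq\rho$, we have $\|\partial_t\varphi\|\leq1/\gamma$. Hence $\max\{|\varphi-u_0|_2,\rho/2\}$ grows by at most $3\delta/(\gamma\sqrt{\lambda_1})$ in time $3\delta$. By (c) for $j-1$ and \eqref{delta}, we get $|\varphi-u_0|_2<\rho_j$.

\emph{Case 2: $j>j_0$.} Then $\rho_j=\infty$, and there is nothing to check.

In both cases $\varphi$ is defined and continuous on $[0,3\delta]\times K$. Since $J\leq J_M$,
\begin{equation}\label{flow}
J(\varphi(t,\pi))\leq J(u(\pi))+\kappa-t,\qquad|\varphi(t,\pi)-u_0|_2<\rho_j .
\end{equation}

\noindent\textbf{Step 2: extension to $P$.} For $s\in[0,1]$ put
\[
\phi(s,\pi):=\varphi(sT(\pi),\pi)-u(\pi)\ \text{ if }\pi\in K,\qquad\phi(s,\pi):=0\ \text{ if }\pi\in(P_j\cup P')\setminus K.
\]
Put also $\phi(0,\pi):=0$ for all $\pi\in P$. The function $T$ vanishes on the boundary of $K$ relative to $P_j\cup P'$. So $\phi$ is continuous on a closed subset of $[0,1]\times P$. By Dugundji's theorem \cite{Dug}, it extends to a continuous map $\phi:[0,1]\times P\to H$.

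Let $O$ be the set of $\pi\in P$ such that, for all $s\in[0,1]$,
\[
\E_\eps(\pi,w(\pi)+\phi(s,\pi))<\E^0(\pi)+\delta,\qquad|u_\eps(\pi,w(\pi)+\phi(s,\pi))-u_0|_2<\rho_j .
\]
By Lemma \ref{Cont}, $O$ is open. By \eqref{kappa} and \eqref{flow}, it contains $P_j$. Take a continuous function $\varsigma:P\to[0,1]$ equal to $1$ on $P_j$ and to $0$ outside $O$. Let $w_j$ be the concatenation of $w_{j-1}$ with the homotopy
\[
(s,\pi)\mapsto w(\pi)+\phi(s\,\varsigma(\pi),\pi).
\]
Then $w_j$ is a deformation, and it satisfies (a) and (c). For $\pi\in K$, \eqref{flow} gives
\[
\E_\eps(\pi,w_j(1,\pi))\leq\E(\pi)+\kappa-T(\pi)=L_k-\delta-\kappa .
\]
For $\pi\in P_j\setminus K$ nothing has moved, and $T(\pi)<0$. This proves (b).
\end{proof}

\begin{proof}[\bf Conclusion of the proof of Theorem \ref{Main}]
We have $\E^0\leq L_k$ and $\delta\leq\beta$. By (a), the deformation $w_k$ therefore satisfies the assumption of Proposition \ref{Link}. Since $P_k=P$, property (b) contradicts the conclusion of that proposition. Hence \eqref{contra} is false for every $R$.
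\end{proof}

\subsection{Proof of the remaining results}

\begin{proof}[\bf Proof of Corollaries \ref{CorBN} and \ref{Corq}]
Assumptions \eqref{Hq}--\eqref{Hg2} hold, with $q=2$ in Corollary \ref{CorBN}. In both cases we can write $f(s)+g(s)=m(s)s$ for $s\neq0$. There are $j\geq0$, $s_0>0$ and a positive $m^*\in(\lambda_j,\lambda_{j+1})$ such that
\[
m(s)>\lambda_j\ \text{ for }s\neq0,\qquad m(s)\leq m^*\ \text{ for }0<|s|\leq s_0.
\]
Set $m(0):=m^*$. Let $H^-$ be the span of the first $j$ eigenfunctions, and let $H^+$ be its orthogonal complement. Then $J(e)<0$ for $e\in H^-\setminus\{0\}$, and $J(v)\geq\frac12(1-m^*/\lambda_{j+1})\|v\|^2-C\|v\|^p$ for $v\in H^+$. So \eqref{LL} holds at $u_0=0$.

It remains to see that $0$ is isolated. By Proposition \ref{Compact}, solutions which tend to $0$ in $H$ tend to $0$ uniformly. Let $u=e+v$ be a solution with $|u|_\infty\leq s_0$, where $e\in H^-$ and $v\in H^+$. Testing the equation with $v-e$ gives
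\[
\|v\|^2-\int_\Omega m(u)v^2=\|e\|^2-\int_\Omega m(u)e^2 .
\]
The left-hand side is positive unless $v=0$, and the right-hand side is negative unless $e=0$. Thus $u=0$, and Theorem \ref{Main} applies.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{CorForce}]
Here $J\in C^2(H)$. At a nondegenerate solution $u_0$, the Hessian is an invertible compact perturbation of the identity. Hence $u_0$ is isolated, and Taylor's formula gives \eqref{LL} for the negative and positive spectral subspaces of the Hessian. Theorem \ref{Main} yields the first statement.

For the second, $g(x,s)=\lambda s+h(x)$ satisfies \eqref{Hg1} and \eqref{Hg2} with $q=2$. The map $u\mapsto-\Delta u-\lambda u-f(u)$ is a local $C^1$ diffeomorphism from $H$ to $H^{-1}(\Omega)$ at $0$. So there is a nondegenerate solution whenever $\|h\|_{H^{-1}}$ is small.
\end{proof}

\end{document}
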